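# $p$-elementary subgroups of maximal rank in higher Cremona groups

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $k$ be an algebraically closed field of characteristic $0$, and $\mathrm{Cr}_n$ the group of birational transformations of $\mathbb P^n_k$. Beauville [Be] proved that for a prime $p\ge 5$, every subgroup $(\mathbb Z/p)^2$ of $\mathrm{Cr}_2$ is conjugate to the $p$-torsion subgroup of the diagonal torus. We extend this to all dimensions. We work with arbitrary rationally connected varieties, and for these we determine exactly the primes for which the statement holds.

**Theorem.–** *Let $p$ be a prime, $X$ a rationally connected variety of dimension $n$, and $G$ a subgroup of $\mathrm{Bir}(X)$ isomorphic to $(\mathbb Z/p)^n$.*

a) *If $p>2n$, there is a birational map $X\dashrightarrow\mathbb P^n$ which carries $G$ onto the $p$-torsion subgroup of the diagonal torus. In particular $X$ is rational, and the subgroups $(\mathbb Z/p)^n$ of $\mathrm{Cr}_n$ form a single conjugacy class.*

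b) *For every $n\ge 2$ and every prime $p\le 2n$, there is a pair $(X,G)$ for which no such map exists.*

For $n=2$ the condition $p>2n$ is Beauville's condition $p\ge5$. The examples in b) are not claimed to be rational, so the best bound for $\mathrm{Cr}_n$ itself may be smaller. We do not settle that question, nor do we determine the $p$-rank of $\mathrm{Cr}_n$ for $5\le p\le n+1$.

Section 1 discusses earlier work and sets up an induction. In §2 we prove a congruence for Lefschetz numbers. We use it in §§3 and 4 to show that, on a model of Fano type, the divisors fixed by nontrivial elements of $G$ form an anticanonical divisor. In §5 we use it again to reach a toric model. The examples are in §6.

## 1. Comments, and first reductions

(1.1) For $p>n+1$, a $p$-elementary subgroup of $\mathrm{Bir}(X)$ has rank at most $n$. This is due to Prokhorov [P1] for $n=3$ and $p\geq 17$, and to J. Xu [X2] in general, using Haution's fixed point theorem [H]. Kollár and Zhuang [K-Z] proved the bound $pn/(p-1)$ for all $p$.

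When $p$ is large with respect to $n$, J. Xu [X1] showed that rank $n$ forces $X$ to be rational. Moraga [M] showed that a variety of Fano type with a large abelian group of rank $n$ is crepant birational to a toric pair. These two results rest on Birkar's boundedness theorems and give no explicit bound. Like [M], we pass between singularities and Fano varieties through plt blow-ups, but we use no boundedness theorem. The idea of estimating the terms of the Lefschetz formula $p$-adically goes back to Atiyah and Bott.

(1.2) Until §6, $p$ is an odd prime and the dimensions $m$ that occur satisfy $2m<p$; in particular $m+2\le p$. We call *full* a faithful action of $G=(\mathbb Z/p)^m$ on an $m$-dimensional variety.

The *inertia group* of a prime divisor is the subgroup of $G$ fixing it pointwise; on a normal variety it has order $1$ or $p$. We denote by $H_X$ the sum of the prime divisors of $X$ with nontrivial inertia. We always take for $K_X$ the divisor of a $G$-invariant rational form. Its coefficients along $H_X$ are congruent to $-1$ modulo $p$. For an invariant divisor $D$, the group acts on $\mathcal O(D)$ through its action on rational functions.

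(1.3) By [H], a $p$-elementary group acting on a projective rationally connected variety of dimension $m\le p-2$ has a fixed point. If the action is faithful, the rank is therefore at most $m$.

Suppose that $X$ is rationally connected with a full action, and that $X\dashrightarrow W$ is an equivariant fibration with rationally connected geometric generic fibre $F$. Let $G_F$ be the kernel of the action on $W$. The rank bound shows that the actions of $G_F$ on $F$ and of $G/G_F$ on $W$ are both full.

(1.4) We use the terminology of [K-M]. A projective pair $(X,B)$ is *of Fano type* if there is a klt pair $(X,\Delta)$ with $\Delta\ge B$ and $-(K_X+\Delta)$ ample. Then $X$ is rationally connected [Z]. The property passes to birational contractions and to generic fibres.

By [BCHM], on a $\mathbb Q$-factorial variety of Fano type one can run the minimal model program (MMP) for any divisor $D$. It ends either with a model where $D$ is semiample, or with a Mori fibre space on whose fibres $-D$ is ample. Moreover, any finite set of exceptional divisors of log discrepancy $\le1$ over a klt pair is the set of exceptional divisors of a $\mathbb Q$-factorial model. These results hold equivariantly and over non-closed fields (see [P2]). We say that $X$ is $G\mathbb Q$-factorial if $X/G$ is $\mathbb Q$-factorial.

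(1.5) We need the following case of [BMSZ], Theorem 1.2 and Corollary 1.3. Let $(Y,\Delta)$ be a projective log canonical (lc) pair of dimension $m$, with $-(K_Y+\Delta)$ nef. Suppose that $\Delta=\sum a_iS_i$, where the $S_i$ are nonzero effective integral divisors whose classes are proportional in $\mathrm{Cl}(Y)\otimes\mathbb Q$. *Then $\sum a_i\le m+1$. If $\sum a_i>m$, then $Y$ is toric, with a toric boundary containing $\lfloor\Delta\rfloor$.*

The main step of the proof is the following.

**Proposition 1.6.–** *Let $X$ be a normal variety of dimension $m<p/2$, with a full action of $G$.*

$(A_m)$ *If $X$ is of Fano type, there is an invariant rational $m$-form with divisor $-H_X$, and $(X,H_X)$ is lc.*

$(B_m)$ *Assume $p>2m+2$. Let $Z\ne0$ be a reduced invariant divisor with no component in $H_X$. Then $(X,\frac12Z)$ is not of Fano type.*

$(C_m)$ *Assume that $X$ is klt and $H_X$ is $\mathbb Q$-Cartier, and let $x$ be a fixed point of $G$. Then near $x$ there is an invariant $m$-form with divisor $-H_X$, the pair $(X,H_X)$ is lc, and $\{x\}$ is an lc centre. Moreover, if $Z$ is a reduced invariant $\mathbb Q$-Cartier divisor with no component in $H_X$, and $(X,\frac12Z)$ is klt, then $x\notin Z$.*

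The assertion $(C_1)$ is clear. In §3 we deduce $(A_m)$ and $(B_m)$ from $(C_1),\dots,(C_m)$. In §4 we deduce $(C_m)$ from $(A_{m-1})$ and $(B_{m-1})$. In §§2–4 the ground field is algebraically closed, and we may take it to be $\mathbb C$.

## 2. A congruence for Lefschetz numbers

(2.1) Let $X$ be a projective klt variety of dimension $m\geq 1$, with a full action. We call an invariant divisor *neutral* if, near each fixed point of $G$, it is the divisor of an invariant rational function. For an invariant divisor $D$ and $g\in G$ we put
$$L(g,D)=\sum_i(-1)^i\,\mathrm{Tr}\bigl(g\mid H^i(X,\mathcal O(D))\bigr)\in\mathbb Z[\zeta],$$
where $\zeta$ is a primitive $p$-th root of unity. Let $\lambda=1-\zeta$, so that $(p)=(\lambda^{p-1})$.

**Lemma 2.2.–** *Let $D,D'$ be invariant $\mathbb Q$-Cartier integral divisors such that $D-D'$ is neutral. Then $L(g,D)\equiv L(g,D')$ modulo $\lambda^{p-m}$ for all $g\ne1$.*

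*Proof :* Let $\pi:\tilde X\to X$ be an equivariant log resolution, and put $\tilde D=K_{\tilde X}+\lceil\pi^*(D-K_X)\rceil$. Since $X$ is klt, $\pi_*\mathcal O(\tilde D)=\mathcal O(D)$. The higher direct images vanish by the Kawamata–Viehweg theorem. The divisor $\tilde D-\tilde D'$ is neutral, so we may assume that $X$ is smooth. The fixed points of $G$ are then isolated, because the tangent characters at such a point form a basis of the character group $\hat G$.

Let $W$ be the union of a $G$-orbit of components of $X^g$, and $w=\dim W<m$. By the holomorphic Lefschetz formula [A-S], its contribution to $L(g,D)$ is
$$a\int_We^{D}\,\Theta,\qquad \Theta=\mathrm{td}(W)\prod_{i=1}^{m-w}(1-b_ie^{y_i})^{-1}.$$
Here $a$ and the $b_i$ are $p$-th roots of unity, with $b_i\ne1$, and the $y_i$ are the Chern roots of the eigenbundles of $g$ in the conormal bundle.

In degrees $\le w$ the exponential and Todd series have denominators prime to $p$. Hence the degree $j$ part of $\Theta$ is a polynomial in Chern classes of $G$-equivariant bundles, with coefficients in $\lambda^{-(m-w+j)}\mathbb Z_{(p)}[\zeta]$. The contribution of $W$ to $L(g,D)-L(g,D')$ is
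$$(a-a')\int_We^D\Theta+a'\int_W(e^D-e^{D'})\Theta .$$
In the first term $\lambda$ divides $a-a'$, and in the second only the degrees $j\le w-1$ of $\Theta$ occur. Both terms are therefore combinations of Chern numbers with coefficients in $\lambda^{1-m}\mathbb Z_{(p)}[\zeta]$. It remains to see that these Chern numbers are divisible by $p$.

If $a\ne a'$, then $W$ contains no fixed point of $G$. The Chern monomials of the second term contain the factor $c_1(\mathcal O(D-D'))$, whose equivariant lift vanishes at the fixed points. So in both cases the monomial lifts to a class $u\in H_G^{2w}(W,\mathbb F_p)$ which vanishes on $W^G$. By the localization theorem [Q], $u$ is killed by a product of Chern classes of nontrivial characters. Such a product is nonzero in $H^*(G,\mathbb F_p)$, so $\int_Wu=0$ in $\mathbb F_p$. ∎

**Corollary 2.3.–** *Assume that $X$ is of Fano type. Let $N$ be a neutral $\mathbb Q$-Cartier divisor which is nef and big.*

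a) *For $g\ne1$, the trace of $g$ on $H^0(X,K_X+N)$ is congruent to $(-1)^m$ modulo $\lambda^{p-m}$.*

b) *Let $D$ be a sum of components of $H_X$ having the same inertia group and the same conormal character. Assume that the coefficients of $N$ along $D$ are divisible by $p$. Then some nonzero section of $K_X+N$ vanishes to order at least $p-m-1$ along $D$.*

*Proof :* We have $L(g,K_X)=(-1)^m$, and $K_X+N$ has no higher cohomology. This gives a).

For b), let $g$ be the element of the inertia group with conormal eigenvalue $\zeta$. If a semi-invariant section vanishes to order $j$ along a component of $D$, then $g$ multiplies it by $\zeta^{j+1}$. So $j$ modulo $p$ is the same for all components. If b) were false, all eigenvalues of $g$ would belong to $\{\zeta,\dots,\zeta^{p-m-1}\}$. By a), a polynomial of degree $<p-m$ with constant term $\pm1$ would then vanish in
$$\mathbb Z[\zeta]/(\lambda^{p-m})=\mathbb F_p[t]/(t-1)^{p-m},$$
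which is impossible. ∎

## 3. Varieties of Fano type

In this section we assume $(C_1),\dots,(C_m)$.

(3.1) Let $X$ be a $G\mathbb Q$-factorial variety of Fano type of dimension $m$ with a full action, and $X\to W$ an equivariant Mori fibre space. Let $F$ be the geometric generic fibre and $f$ its dimension. The action of $G_F$ on $F$ is full, and $H_F$ is the restriction of $H_X$.

The restriction to $F$ of an invariant divisor $D$ of $X$ is numerically equivalent to $-\deg(D)K_F$, for some rational number $\deg(D)$. The $G$-orbits of horizontal components of $H_X$ give a decomposition $H_F=D_1+\dots+D_s$. The inertia group and the conormal character are constant along each $D_i$. Let $d$ be the largest of the numbers $\deg D_i$.

We have $1\le s\le f+1$. Indeed $G_F$ has a fixed point, which is an lc centre of $(F,H_F)$ by $(C_f)$, so $s\ge1$. For the other inequality, let $\bar D_i$ be the image of $D_i$ in $Y=F/G_F$. The pair $\bigl(Y,(1-\frac1p)\sum\bar D_i\bigr)$ is klt and log Fano, so (1.5) gives $s(1-\frac1p)\le f+1$. As $p>2f$, this implies $s\le f+1$ when $f\ge2$. When $f=1$, the divisor $H_F$ consists of two points of $\mathbb P^1$.

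**Proposition 3.2.–** *In this situation $\deg H_F=1$, that is, $K_F+H_F\equiv0$.*

*Proof :* We may assume $f\ge2$. The divisor $R=K_F+H_F$ is neutral by $(C_f)$. If $\deg R<0$, Corollary 2.3 a) applied to $-R$ gives a nonzero section of $-H_F$, which is absurd.

Assume $\deg R>0$. Corollary 2.3 b) gives
$$(p-f-1)\,d\le\deg(K_F+R)<\deg H_F\le s\,d .$$
Thus $p\le f+s\le 2f+1$. Since $p>2m$, this forces $p=2f+1$, $s=f+1$ and $f=m$.

So $F=X$, and $Y$ is $\mathbb Q$-factorial with Picard number $1$. It is toric by (1.5). Its Cox ring is a polynomial ring in $f+1$ variables, graded by $\mathrm{Cl}(Y)$, and the classes of any $f$ of the variables generate $\mathrm{Cl}(Y)$.

Let $P_0,\dots,P_f$ be the equations of the $\bar D_i$. The pair
$$\Bigl(\mathbb A^{f+1},\ \bigl(1-\tfrac1p\bigr)\sum\mathrm{div}P_i\Bigr)$$
is klt, since it is an orbifold cone over a klt log Fano pair. Blowing up the origin gives $\sum\mathrm{mult}_0P_i<f+2$. Hence each $P_i$ has a nonzero linear part.

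If these linear parts were independent, we would have $\sum\bar D_i\sim-K_Y$, hence $\deg R=0$. So we may assume that the linear parts of $P_0,\dots,P_e$ form a minimal dependent set. These $e+1$ polynomials have the same class $\delta\in\mathrm{Cl}(Y)$.

Complete $P_1,\dots,P_e$ to a system of local coordinates. Give weight $2$ to $P_1,\dots,P_e$, and weight $1$ to the other coordinates. Then $P_0$ has weight $\ge2$, and the klt condition gives
$$\bigl(1-\tfrac1p\bigr)(f+e+2)<f+e+1 .$$
This means $p<f+e+2$, so $e=f$. Thus all the $P_i$, and at least $f$ of the variables, have class $\delta$. Therefore $\mathrm{Cl}(Y)=\mathbb Z\delta$, and the last variable has class $a\delta$ with $a\ge1$. Then $K_Y+\sum\bar D_i$ has class $(1-a)\delta$, which contradicts $\deg R>0$. ∎

(3.3) *Proof of $(A_m)$.* After a small modification, $X$ is $G\mathbb Q$-factorial. Put $R=K_X+H_X$. If $R$ or $-R$ were not pseudo-effective, the corresponding MMP would end with a Mori fibre space contradicting Proposition 3.2. Hence $R\equiv0$. In particular $R$ has no higher cohomology, and $h^0(R)\le1$.

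By $(C_m)$ the divisor $R$ is neutral. Lemma 2.2 shows that every $g\ne1$ has trace congruent to $1$ modulo $\lambda^2$ on $H^0(X,R)$. So this space is the trivial one-dimensional representation, which gives an invariant form $\Omega$ with divisor $-H_X$.

The pair $(X,H_X)$ is lc if and only if $\Omega$ has at most simple poles on every model. We may thus replace $X$ by its anticanonical model, so that $-K_X\sim H_X$ is ample. Suppose that the lc threshold $c$ of $H_X$ is $<1$. As $-(K_X+cH_X)$ is ample, the vanishing theorem of [F] shows that any two lc centres of $(X,cH_X)$ meet. There is therefore a unique minimal lc centre. It is $G$-stable, and of Fano type by subadjunction [F-G], so it contains a fixed point. But $(X,cH_X)$ is klt at the fixed points by $(C_m)$, a contradiction. ∎

(3.4) *Proof of $(B_m)$.* Suppose that $(X,\frac12Z)$ is of Fano type. After a small modification, run the MMP for $-Z$. We reach the situation (3.1), with $(F,\frac12Z|_F)$ klt and $0<\deg Z<2$.

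By $(C_f)$ the divisor $Z|_F$ avoids the fixed points of $G_F$, so it is neutral. By Proposition 3.2 we have $d\ge1/(f+1)$. Corollary 2.3 b) now gives
$$1>\deg Z-1\ge\frac{p-f-1}{f+1},$$
which contradicts $p>2m+2$. ∎

## 4. The fixed points

We prove $(C_m)$ for $m\ge2$. Note that $(B_{m-1})$ applies, since $p>2(m-1)+2$. Let $Z$ be as in $(C_m)$; we allow $Z=0$.

(4.1) We use an equivariant plt blow-up of $(X,\frac12Z)$ at $x$. This is a projective birational morphism $h:X'\to X$ whose exceptional locus is a prime divisor $E=h^{-1}(x)$, with the following properties, where primes denote strict transforms:

- the pair $(X',E+\frac12Z')$ is plt;
- $-E$ and $-(K_{X'}+E+\frac12Z')$ are $h$-ample.

To construct it, apply [Xu], Lemma 1, to the quotient pair and normalize in $k(X)$. The exceptional divisor obtained is connected and normal, hence irreducible. The divisors $K_{X'}$, $E$, $Z'$ and $H':=H_X'$ are $\mathbb Q$-Cartier.

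The pair $(E,\mathrm{Diff}_E(\frac12Z'))$ is klt and log Fano. By (1.3), the inertia group $I$ of $E$ has order $p$, and the action of $G/I$ on $E$ is full.

Let $P$ be a prime divisor of $E$. Near a general point of $P$, the pair $(X',E)$ is analytically isomorphic to $(\mathbb C^m,\{u=0\})/\mu_r$, where $\mu_r$ acts on two coordinates $u,v$, freely outside $\{u=v=0\}$. The coefficient of $P$ in the different is $1-\frac1r+\frac b{2r}$. Here $b$ is the order along $\{v=0\}$ of the restriction to $\{u=0\}$ of an equation of $Z'$ on the cover.

**Lemma 4.2.–** a) *If $P\not\subset H_E$, then $X'$ is smooth at the generic point of $P$, and $P\not\subset H'\cup Z'$.*

b) *If $P\subset H_E$, then near a general point of $P$ the pair $(X',E+H')$ is the product of a smooth variety and a toric surface with its full boundary. Moreover $P\not\subset Z'$.*

*Proof :* a) By $(B_{m-1})$ applied to the orbit of $P$, the coefficient of $P$ in the different is $<\frac12$. So $r=1$ and $b=0$. The subgroup fixing $P$ pointwise is $I$, so a component of $H'$ through $P$ would have inertia group $I$. This is impossible, because the fixed locus of $I$ is smooth wherever $X'$ is smooth.

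b) The subgroup $G_P$ fixing $P$ pointwise has rank $2$. Its lifts to $\mathbb C^m$ form a finite group, which preserves $\{u=0\}$ and fixes $\{u=v=0\}$ pointwise. We can therefore choose $u,v$ semi-invariant and the other coordinates invariant. Then $G_P$ is contained in the two-dimensional torus $(\mathbb C^*)^2/\mu_r$, so it is the $p$-torsion subgroup of this torus. The divisors with nontrivial inertia are thus exactly $\{u=0\}$ and $\{v=0\}$.

Suppose $P\subset Z'$. The different has coefficients $<1$, so $b=1$. We can then take for $v$ a semi-invariant equation of $Z'$. This makes a component of $Z'$ a component of $H'$, contrary to the hypothesis. ∎

(4.3) The $\mathbb Q$-Cartier divisor $Z'$ contains no prime divisor of $E$, so it is disjoint from $E$. Thus $x\notin Z$.

The lemma also gives $\mathrm{Diff}_E(H')=H_E$. By $(A_{m-1})$, the divisor $K_{X'}+E+H'$ is therefore numerically trivial over $X$. So $H'$ is $h$-ample, and $R^1h_*\omega_{X'}(H')=0$. Consider the exact sequence
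$$0\to\omega_{X'}(H')\to\omega_{X'}(E+H')\to\mathcal Q\to0 .$$
The first two sheaves are Cohen–Macaulay ([K-M], 5.25), so $\mathcal Q$ is a reflexive sheaf on $E$. By the lemma, the residue identifies $\mathcal Q$ with $\omega_E(H_E)$ in codimension one, hence everywhere.

The invariant form on $E$ given by $(A_{m-1})$ is thus the residue of a section $\Omega$ of $\omega_{X'}(E+H')$, defined over a neighbourhood of $x$. By averaging we may assume $\Omega$ invariant. The effective $\mathbb Q$-Cartier divisor $\mathrm{div}\,\Omega+E+H'$ contains no prime divisor of $E$, so it is disjoint from $E$.

Hence $\mathrm{div}\,\Omega=-H_X$ near $x$, and $E$ has log discrepancy $0$ for $(X,H_X)$. Since $(E,H_E)$ is lc, the pair $(X,H_X)$ is lc near $x$ by inversion of adjunction [K]. This proves $(C_m)$, and Proposition 1.6. ∎

## 5. Construction of a toric model

We prove part a) of the Theorem in a form suited to induction.

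**Proposition 5.1.–** *Let $k$ be any field of characteristic $0$ containing the $p$-th roots of unity. Let $X$ be a geometrically rationally connected $k$-variety of dimension $n<p/2$, with a full action of $G$. Then $k(X)=k(t_1,\dots,t_n)$ for some semi-invariant functions $t_i$.*

The $t_i$ identify $G$ with a subgroup of $\mathbb G_m^n$, which must be its $p$-torsion subgroup. We argue by induction on $n$, the case $n=0$ being trivial.

(5.2) Suppose first that there is an equivariant fibration $X\dashrightarrow W$ with rationally connected geometric generic fibre $F$, and $0<\dim W<n$. Write $G=G_F\times G'$. By (1.3) and induction, $k(W)$ is generated by $\dim W$ semi-invariants.

We have $k(X)=k(X)^{G'}\otimes_{k(W)^{G'}}k(W)$. So the induction hypothesis also applies to the action of $G_F$ on the extension $k(X)^{G'}/k(W)^{G'}$. This gives the remaining generators.

*From now on we assume that there is no such fibration.* Every equivariant MMP for the canonical divisor then ends with a $G\mathbb Q$-factorial klt Fano variety whose quotient has Picard number $1$. On such a model $X$, Proposition 1.6 gives an invariant form $\Omega$ with divisor $-H_X$; it can be chosen over $k$, since it is unique up to a scalar.

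Let $s$ be the number of $G$-orbits of components of $H_X$ over $k$. By (1.5) we have $s\le n+1$. *We choose the model $X$ so that $s$ is maximal*, and write $H=H_X$.

(5.3) Let $U=X\smallsetminus H$. Let $C$ be the group of invariant divisors on $U$, modulo the divisors of invariant functions. Each character $\chi$ of $G$ is that of a semi-invariant rational function $\varphi_\chi$. The class of $\mathrm{div}\,\varphi_\chi$ defines a homomorphism $\partial:\hat G\to C$.

**Lemma 5.4.–** *The group $C$ is zero.*

*Proof :* Suppose not. Among the effective invariant divisors on $X$ with nonzero class in $C$, choose one of minimal anticanonical degree, say $E$. It is the orbit of a prime divisor not contained in $H$.

Let $D$ and $\bar E$ be the images of $H$ and $E$ in $Y=X/G$. The pair $(Y,D)$ is lc, and $K_X+H$ is the pull-back of $K_Y+D$. Fix a log resolution $\tilde Y$ of $(Y,D+\bar E)$. Let $e$ be the number of its exceptional divisors with log discrepancy $0$ for $(Y,D)$.

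Applying (1.4) to $(Y,(1-\varepsilon)D)$ for small $\varepsilon>0$, we get a $\mathbb Q$-factorial model $Y'\to Y$ which extracts exactly these $e$ divisors. Let $X'$ be its normalization in $k(X)$. The log Fano pair $(X,(1-\varepsilon)H)$ pulls back to a klt pair with effective boundary on $X'$, so $X'$ is of Fano type.

By $(A_n)$ there is a form with divisor $-H_{X'}$. It is proportional to $\Omega$, so $H_{X'}$ contains the exceptional divisors. Thus $H_{X'}$ consists of $s+e$ orbits, while $Y'$ has Picard number $1+e$.

Now run the MMP on $Y'$ for the strict transform of $\bar E$. After some flips one of three things happens.

(i) *The divisor $\bar E$ is contracted.* The Picard number is then $e$, and there are still $s+e$ orbits of divisors with nontrivial inertia. An equivariant MMP for the canonical divisor contracts $e-1$ further orbits, and ends with a model as in (5.2) having at least $s+1$ such orbits. This contradicts the maximality of $s$.

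(ii) *The divisor $\bar E$ becomes semiample but not big.* It then defines a fibration of the kind excluded in (5.2).

(iii) *The divisor $\bar E$ becomes nef and big*, on a model $Y''$ isomorphic to $Y'$ in codimension one. Let $X''$ be the normalization of $Y''$ in $k(X)$, and let $E''$, $\bar E''$ be the transforms of $E$, $\bar E$.

We claim that $E''$ contains no lc centre of $(X'',H_{X''})$. Let $\alpha,\beta$ be the morphisms from a common resolution to $\tilde Y$ and $Y''$. Since $\beta^*\bar E''$ is nef, the negativity lemma gives
$$\beta^*\bar E''\le\alpha^*\alpha_*\beta^*\bar E''.$$
The divisor $\alpha_*\beta^*\bar E''$ is supported on the strict transform of $\bar E$ and on exceptional divisors of positive log discrepancy. An lc place $v$ of $(Y,D)$ is centred on $\tilde Y$ at a stratum of the divisors of log discrepancy $0$. By the normal crossing condition, this stratum is not contained in that support. Hence $v(\bar E'')=0$, which proves the claim.

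By $(C_n)$, the divisor $E''$ therefore avoids the geometric fixed points of $G$, so it is neutral. Take $K_{X''}=-H_{X''}$. By Corollary 2.3 a), every $g\ne1$ has trace congruent to $(-1)^n$ modulo $\lambda^2$ on
$$V=H^0(X'',E''-H_{X''}).$$

Let $\varphi\in V$ be a nonzero semi-invariant, with character $\chi$. On $X$, the invariant divisor $\mathrm{div}\,\varphi+E-H$ is effective, and its degree is smaller than that of $E$. So its class in $C$ is zero, that is, $\partial\chi=-[E]$.

Since $[E]\ne0$, the characters of $V$ lie in an affine subspace of $\hat G$ which does not contain $0$. Some $g\ne1$ therefore acts on $V$ as the scalar $\zeta$, and
$$\zeta\dim V\equiv(-1)^n\pmod{\lambda^2}.$$
Reducing modulo $\lambda$ gives $\dim V\equiv(-1)^n$ modulo $p$. Hence $\zeta\equiv1$ modulo $\lambda^2$, which is false. ∎

(5.5) *End of the proof.* By the lemma, every character of $G$ is that of a semi-invariant unit on $U$. Choose such units $u_1,\dots,u_n$ for a basis of $\hat G$. They are multiplicatively independent modulo constants. Indeed $k$ is algebraically closed in $k(X)$, so a relation would give one whose exponents are not all divisible by $p$.

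Their divisors are thus independent elements of degree $0$ in the group $\mathbb Z^s$ of invariant divisors supported on $H$. So $s=n+1$. By (1.5), $X_{\bar k}$ is toric with a boundary containing $H$. This boundary equals $H$, because both are anticanonical. Therefore $U_{\bar k}$ is a torus.

The $u_i$ span a subgroup of finite index in its character lattice $\mathcal O(U_{\bar k})^*/\bar k^*$. Hence $G$ and $\mathrm{Gal}(\bar k/k)$ act trivially on this lattice. By Hilbert's theorem 90, a basis of the lattice lifts to units $t_1,\dots,t_n$ on $U$. These are semi-invariant and generate $k(X)$. ∎

## 6. The primes $p\le 2n$

(6.1) We take $k$ algebraically closed again, and prove part b). Let $p=2$ and $n\ge2$. Let $(\mathbb Z/2)^n$ act on $(\mathbb P^1)^n$ through the Klein group on the first factor, and by sign changes on $n-2$ other factors. There is no fixed point. For abelian groups the existence of a fixed point is a birational invariant of smooth projective varieties ([R-Y], Appendix), so this action is not birational to the diagonal one.

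(6.2) For odd $p$ we use another invariant. Let $\Lambda(X)$ be the space of rational $n$-forms whose order is $\ge-1$ along every divisorial valuation of $k(X)$, and $\ge0$ along those with trivial inertia in $G$. For the diagonal action on $\mathbb P^n$, such a form has at most simple poles along the coordinate hyperplanes and no other poles. Hence $\dim\Lambda(\mathbb P^n)\le1$.

Let $p<2n$ be an odd prime. Let $B\subset\mathbb P^n$ be the union of the coordinate hyperplanes, and $\Phi$ the Fermat hypersurface of degree $p$. Let $X$ be the double covering of $\mathbb P^n$ branched along $\Phi$ and the hyperplane at infinity. Its affine equation is
$$w^2=1+x_1^p+\dots+x_n^p ,$$
and $G=\mu_p^n$ acts on the $x_i$. (Abelian coverings of this kind are studied in [L].) The branch divisor has simple normal crossings and degree $p+1\le2n$. So $X$ is a klt Fano variety, hence rationally connected.

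Let $B_X$ be the reduced inverse image of $B$. Then $K_X+B_X$ is the pull-back of $K_{\mathbb P^n}+B+\frac12\Phi$. The pair $(X,B_X)$ is therefore lc, and its lc places lie over toric valuations. A toric divisorial valuation has an inertia group of order $p$, and so do its extensions to $k(X)$, because $p>2$. It follows that $H^0(X,K_X+B_X)\subset\Lambda(X)$.

This space contains the two independent forms
$$\theta=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}\qquad\text{and}\qquad\frac\theta w .$$
So the action on $X$ is not birational to the diagonal one. This completes the proof of the Theorem. ∎
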